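# Absence of Quantum Melting to All Orders for the Wigner Crystal of Rotating Dipolar Fermions in the Lowest Landau Level

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the exact ground states of two-dimensional rotating dipolar fermions in the lowest Landau level, in the thermodynamic limit, without an ansatz or a melting criterion. For every $M$ and all sufficiently small filling factors $\nu$, we prove that all but a fraction $\nu^M$ of the particles are centers of defect-free triangular crystals of radius $\nu^{-M}$ lattice constants. The mean square displacement over such a crystal is of order $\nu$, and we determine its coefficient. The correlation energy has a complete asymptotic series in $\nu$, and any incompressibility plateau is narrower than every power of $\nu$. The same statements hold for holes near $\nu=1$. The thresholds in $\nu$ are not evaluated numerically.

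## I. INTRODUCTION

Ultracold polarized atoms and molecules give access to strongly correlated matter with a known interaction [1]. Under rapid rotation, a thin dipolar Fermi gas is confined to the lowest Landau level (LLL), and its ground state depends only on the filling factor $\nu$. Quantum Hall liquids are expected at larger $\nu$, and a Wigner crystal (WC) [2] at small $\nu$.

Baranov, Fehrmann and Lewenstein [3] compared the Maki–Zotos crystal [4] with Laughlin states, treated phonon interactions at one loop, and estimated that the WC is stable for $\nu<1/7$. Cheng, Jheng and Jiang [5] combined harmonic phonons with Lindemann's criterion and found local stability for $\nu<1/15$ and $\nu>14/15$. A later single-mode calculation found Laughlin liquids unstable for $\nu\le1/7$ [6]. Crystals with phonon correlations go back to Lam and Girvin [7]. These works assume the lattice or compare selected trial states, so they do not determine the true ground state.

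The classical problem was solved recently. OpenAI [8] proved the universal optimality of the triangular lattice conjectured by Cohn and Kumar [9], and uniqueness among periodic configurations followed [10]. Complete semiclassical expansions are known for finitely many degrees of freedom [11] and for many labelled oscillators in a nondegenerate well [12]. They do not cover the WC, whose phonons are gapless and whose labelling is destroyed by dislocations. An energy estimate of any fixed order still leaves room for a power-law density of defects.

In this paper we prove that the exact ground state is crystalline on every length scale that is a power of $1/\nu$. We write anharmonic phonon theory as a sum of squares, an idea studied for other systems by Hastings [13]. We do this on each defect-free region, with a total error that stays small at all these scales. The errors are then paid for by the classical energy of the defects.

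Section II states the results and splits the classical energy into nonnegative local terms. Section III treats the collective modes of a defect-free region. Section IV gives matching bounds on the correlation energy, and Section V the mean square displacement. Section VI gives the conclusions and limitations.

## II. HAMILTONIAN AND LOCAL ENERGY OF THE WIGNER CRYSTAL

### Model and results

We take zero sample thickness and set the density and the dipolar strength to one. There are $N$ fermions on a square torus of area $N$ with $N/\nu$ flux quanta. With $l_0$ the magnetic length, put $h=2l_0^2=\nu/\pi$. We identify positions $x_i$ with complex numbers $z_i$. An LLL wave function is locally $\Psi=F(z)e^{-\sum|z_i|^2/2h}$ with $F$ holomorphic. Its energy is

$$\langle U\rangle=\int U|\Psi|^2,\qquad U=\frac12\sum_i\sum_{y\in X\setminus x_i}|x_i-y|^{-3},\tag{1}$$

where $X$ is the periodically extended configuration. Let $E_N$ be the minimum of $\langle U\rangle$.

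Let $\Lambda$ be the triangular lattice with constant $a=(2/\sqrt3)^{1/2}$, and $H_n$ the hexagon of sites within $n$ steps of the origin. The dynamical matrix

$$\Phi(k)=\sum_{v\in\Lambda\setminus0}(1-\cos k\cdot v)\,\nabla\nabla|v|^{-3}\tag{2}$$

has eigenvalues $\lambda_1,\lambda_2$. We write $\langle\cdot\rangle_{\rm BZ}$ for the Brillouin-zone average.

A *bond* $\beta$ joins two particles closer than $3a/2$. Its strain $\varepsilon_\beta$ is its length minus $a$. A particle is *regular* if it has exactly six bonds, ending within $a/100$ of the vertices of a regular hexagon of radius $a$ around it.

Put $\delta=h^{1/3}$. For a regular particle define $\chi_i=\Theta(\sum\varepsilon_\beta^2/\delta^2)$, summing over the twelve bonds of its hexagon. Otherwise put $\chi_i=0$. Here $\Theta$ decreases smoothly from 1 on $[0,1]$ to 0 on $[2,\infty)$, with $1-\Theta(t)=e^{-1/(t-1)}$ just above $t=1$. The number of defects is measured by $\mathcal D=\sum_i(1-\chi_i)$.

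We call $i$ the *center of a perfect crystal of radius $n$* if every particle within $n+1$ bonds of it has $\chi>0$. Choose one neighbor of $i$ and continue from triangle to triangle. Since $H_n$ is simply connected, this gives an orientation-preserving *chart* $\sigma_i:H_n\to X$.

The rigidity theorem of Ref. [14] states that $\|\nabla y-Q\|_2\le C\|\mathrm{dist}(\nabla y,SO(2))\|_2$ for some rotation $Q$, with $C$ unchanged by dilating the domain. Apply it to the piecewise affine extension $y$ of $\sigma_i$ on nested dyadic hexagons. It gives $|\nabla y-Q|\le C\delta\ln(2n)$ everywhere, with a single $Q$. For $n$ at most a power of $1/h$, the chart is therefore injective and covers a region with no vacancy, interstitial or dislocation. Define

$$u_n(i)^2=\min_{I\ \rm rigid}\frac1{|H_n|}\sum_{v\in H_n}|\sigma_i(v)-I(v)|^2,\qquad \Gamma_n^2=\frac1{Na^2}\Big\langle\sum_iu_n(i)^2\Big\rangle,$$

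with $u_n(i)=0$ if $i$ is not such a center.

**Main result.** *There are constants $e_0,e_1,\dots$ with the following property. For every $M$ there are $\nu_M>0$ and $C$ such that, for $\nu\le\nu_M$ and all $N\ge\nu^{-C}$,*

$$\Big|\frac{E_N}N-\sum_{m=0}^Me_mh^m\Big|\le C\nu^{M+1},\qquad e_0=\frac12\sum_{v\ne0}|v|^{-3},\qquad e_1=\frac18\big\langle(\sqrt{\lambda_1}+\sqrt{\lambda_2})^2\big\rangle_{\rm BZ}.\tag{3}$$

*In every ground state, the expected fraction of particles that are not centers of perfect crystals of radius $\nu^{-M}$ is at most $\nu^M$. Moreover, for $1\le n\le\nu^{-M}$,*

$$\left|\Gamma_n^2-\frac{\sqrt3\,\nu}{8\pi}\left\langle\frac{(\sqrt{\lambda_1}+\sqrt{\lambda_2})^2}{\sqrt{\lambda_1\lambda_2}}\right\rangle_{\rm BZ}\right|\le C\Big(\frac\nu{n^2}+\nu^2|\ln\nu|^C\Big).\tag{4}$$

### Decomposition of the potential

We use the following result of Ref. [8] (Lemma 6.2, restated in Ref. [10]). *For every Gaussian $G_s=e^{-|x|^2/s^2}$ there is a real radial Schwartz function $F_s\le G_s$ with $\hat F_s\ge0$, such that $F_s=G_s$ on $\Lambda\setminus0$ and $\hat F_s=0$ at the nonzero reciprocal lattice vectors.*

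For a pair potential $V$, let $\mathcal E[V]$ be the energy of $X$ minus $N$ times the lattice energy per particle. Put $\varrho=\sum_{y\in X}\delta_y-1$. Call a radial $g\ge0$ admissible if it vanishes on $\Lambda\setminus0$. Call a real radial $\psi$ admissible if $\hat\psi$ vanishes at the nonzero reciprocal vectors. For such functions,

$$\mathcal E[g]=\frac12\sum_i\sum_{y\ne x_i}g(x_i-y),\qquad \mathcal E[\psi*\psi]=\frac12\int|\psi*\varrho|^2.\tag{5}$$

Each $G_s$ is a Schwartz limit of sums $g+\psi*\psi$. Indeed, take $g=G_s-F_s$ and $\hat\psi=\vartheta\,p\,(\hat F_s/p^2+t)^{1/2}$ with $t>0$ small. Here $\vartheta$ is a wide cutoff, and $p$ is a polynomial in $|k|^2$ with simple zeros on the reciprocal shells in its support.

To obtain strict stability, set $g_0=e^{-|x|^2}\sin^2(\pi t)/t^2$ with $t=|x|^2/a^2$. Fix a nonzero radial $\psi_0$ with $0\le\psi_0\le Ce^{-|x|^{1/2}}$ and with $\hat\psi_0$ supported in a small disc.

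Gaussians span a dense subspace of the radial Schwartz functions, because their derivatives in $s$ generate the radial Hermite functions. Hence $g_0+\psi_0*\psi_0$ is approximated as closely as we wish by $\int m(s)G_s\,ds$, with $m$ bounded and compactly supported in $(0,\infty)$. Subtract $\epsilon_0$ times this integral from

$$|x|^{-3}=\frac4{\sqrt\pi}\int_0^\infty G_s\,s^{-4}ds,$$

with $\epsilon_0>0$ so small that the remaining weight is positive.

For very small $s$, cut $G_s$ off between $|x|=a/4$ and $a/2$. For $s\ge s_1\gg1$, cut it off in momentum space. Approximate the intermediate Gaussians as above. This gives

$$|x|^{-3}=\epsilon_0(g_0+\psi_0*\psi_0)+g+\sum_{m=1}^{m_1}\psi_m*\psi_m+4\sqrt\pi\int_{s_1}^\infty\psi^{(s)}*\psi^{(s)}\frac{ds}{s^2}+\mathsf r.\tag{6}$$

Here $g$ and the $\psi_m$ are admissible and rapidly decreasing, and $g\ge c>0$ for $|x|\le a/4$. The function $\hat\psi^{(s)}$ is $e^{-s^2k^2/8}$ times a fixed cutoff near $k=0$. Any prescribed Schwartz seminorm of $\mathsf r/\epsilon_0$ can be made as small as we wish.

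### Rigidity

Let $\mu_0\propto\exp[-(1+|x|^2)^{1/8}]$ have integral one, and define

$$d(x)=\sum_{y\ne y'\in X}\mu_0(x-y)\,g_0(y-y')+\mu_0*|\psi_0*\varrho|^2(x).$$

If $d(0)\to0$ along a sequence of configurations, a subsequence converges locally to a rigid copy of $\Lambda$. To see this, note that a crowded unit square at $y$ with $m$ particles contributes at least $cm^2\mu_0(y)$ to $d(0)$. This controls the tails of $\psi_0*\varrho$. A limit configuration thus has $\psi_0*\varrho=0$, and all its squared distances are positive integer multiples of $a^2$.

As in Ref. [15], its differences generate a lattice of minimal distance at least $a$. Such a lattice has density at most one, with equality only for $\Lambda$. Since $\psi_0\ge0$, the equation $\psi_0*\varrho=0$ forces equality and forbids vacancies.

The zero of $g_0$ at $|x|=a$ is nondegenerate, so $\varepsilon_\beta^2\le Cd$ near a bond. Assembling triangles now gives a quantitative statement. Put

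$$\Delta(x,t)=Ct^C\int_{|y-x|\le Ct}d(y)\,dy,\qquad t\ge1.$$

If $\Delta(x,t)$ is below a small constant $\Delta_0$, then within distance $t$ of $x$ the configuration is a rigid copy of $\Lambda$, up to displacements $\Delta(x,t)^{1/2}$.

### The remainder

We claim that $\mathcal E[\mathsf r]=\int\mathfrak f$ with $|\mathfrak f|\le\mu*d$. Here $\mu\ge0$ is radial and rapidly decreasing, and $\|\mu\|_1$ is bounded by a fixed Schwartz seminorm of $\mathsf r$. The argument is a resummation like that of Ref. [16].

Let $t_i$ be the largest $t$ with $\Delta(x_i,t)\le\Delta_0$, or zero if there is none. Label the particles in that disc by $\sigma$. Expand each distance $|\sigma(v)-x_i|$ in the bond strains. The linear coefficients grow polynomially in $|v|$, and the remainder is at most $C|v|^C\Delta(x_i,C|v|)$. The contribution of particle $i$ to $\mathcal E[\mathsf r]$ is therefore

$$\sum_\beta c_\beta\,\varepsilon_{\sigma\beta}+O(\mu*d(x_i)).$$

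The $c_\beta$ decrease rapidly and may be averaged over the lattice rotations. Terms at distance $t>t_i$ belong to the error, since $\Delta(x_i,t)>\Delta_0$. For crowded squares we sum over their particles and use $d\ge cm^2$.

Transfer each term $c_\beta\varepsilon_{\sigma\beta}$ to the two ends of its bond. Up to the same error, particle $j$ receives a fixed multiple of

$$\sum_{\beta\ni j}\varepsilon_\beta=\frac{2\sqrt3}a\,\alpha_j+O(d),$$

where $\alpha_j$ is its Voronoi area minus one. As $\sum_j\alpha_j=0$, we may subtract this multiple of $\alpha_j$ from every particle. If $t_j<5a$, we spread the area over the Voronoi cell, where $d\ge c$. Smearing with a fixed bump function gives $\mathfrak f$.

Choose (6) so that $\|\mu\|_1\le\epsilon_0/4$, and define the local energy

$$\begin{aligned}f_i={}&\frac12\sum_{y\ne x_i}g(x_i-y)+\int_{{\rm Vor}_i}\Big[\Big(\frac{\epsilon_0}2-\|\mu\|_1\Big)d+(\mu*d+\mathfrak f)\\&+\frac12\sum_{m=1}^{m_1}|\psi_m*\varrho|^2+2\sqrt\pi\int_{s_1}^\infty|\psi^{(s)}*\varrho|^2\frac{ds}{s^2}\Big].\end{aligned}\tag{7}$$

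Every term is nonnegative, and

$$U-Ne_0=\sum_if_i,\qquad |\alpha_i|\le C(1+f_i),\qquad f_i\ge c\delta^2\ \text{ if }\chi_i<1.\tag{8}$$

The second relation holds because $d\ge c$ in a void. For the third, either another particle lies within $a/4$, or the cell contains a disc of radius $a/8$ on which $d\ge c\delta^2$.

## III. DYNAMICAL MATRIX AND ANHARMONIC COLLECTIVE MODES

Fix a large number $M'$. We write $A\lesssim B$, or $A=\tilde O(B)$, for $|A|\le C|\ln h|^CB$, and call $\tilde O(h^{M'})$ *negligible*. With $\kappa=1/100$, consider scales and a weight

$$h^{-\kappa}\le\ell\le h^{-M'},\qquad R=h^{-\kappa}\ell,\qquad\rho=h^{-\kappa}R,\qquad w(x)\propto(1+|x|^2/R^2)^{-n_0},$$

normalized by $\sum_{H_\rho}w=1$. All series below are truncated at a large fixed order that depends on $M'$. We then choose $n_0$ so large that the weight outside $H_\rho$ is negligible.

Suppose a chart covers $H_{9\rho}$. Write $z_{\sigma v}=e^{i\theta}(v+u_v)$, and let $\nabla u$ denote the differences along two primitive vectors. Fix a radial bump $\vartheta$ and assume

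$$|\theta-\theta(X)|\le h^{1/2}/R,\qquad\theta(X)=\arg\sum_v\vartheta(v/R)\,\bar v\,z_{\sigma v}.\tag{9}$$

Then $|\nabla u|\lesssim\delta$. We set $\nabla u=0$ outside $H_{8\rho}$. All kernels below decay rapidly beyond $\ell$, so this changes the weighted identities only negligibly.

Let $f^\ell_v(\nabla u)$ be (7) on the infinite displaced lattice, with the terms $s>\ell$ dropped. It has no constant or linear term, and its quadratic part dominates the squared linearized strains at $v$. Its Taylor kernels are summable and decay rapidly beyond $\ell$. We replace $f^\ell$ and $\alpha$ by Taylor polynomials, with negligible error.

For polynomials in $z,\bar z$, define the LLL product

$$A\star B=\sum_\gamma\frac{(-h)^{|\gamma|}}{\gamma!}\,\partial^\gamma A\,\bar\partial^\gamma B.$$

We shall construct polynomials $B_x$ in $\nabla u$ such that

$$\sum_{v\in H_\rho}w(v)\,(f^\ell_v-P\alpha_v-e_*)\ \ge\ \sum_x\bar B_x\star B_x+c\sum_xw|\xi_x|^2-\tilde O(h\ell^{-2}+h^{M'}).\tag{10}$$

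Here $\xi$ is the long-wavelength part of $\nabla u$. The zero-point energy $e_*$ and pressure $P$ are polynomials in $h$ without constant term, and are independent of $\ell$.

### Separation of the modes

The matrix $\Phi$ is comparable to $|k|^2$ and satisfies $|\partial^j\Phi|\le C|k|^{2-j}$. Dropping $s>\ell$ changes it by

$$4\sqrt\pi\,k\otimes k\int_\ell^\infty\hat\psi^{(s)}(k)^2s^{-2}ds,$$

which has relative size $1/\ell$. Let $\Phi_*$ be a smooth modification of $\Phi$ on $|k|<1/2\ell$, comparable to $|k|^2+\ell^{-2}$ and with the same symmetry. Put $\omega=\frac12\sqrt{\det\Phi_*}$.

Choose smooth radial filters with $\phi_>^2+\phi_<^2=1$, where $\phi_>$ rises from 0 to 1 between $1/\ell$ and $2/\ell$. Let $\phi$ rise from 0 to 1 between $1/2\ell$ and $1/\ell$. Define

$$\eta=\Phi_*^{1/2}\phi_>u,\qquad b=\frac{\eta_1-i\eta_2}{\sqrt2},\qquad u^b=\phi\,\Phi_*^{-1/2}\eta,\qquad\xi=\phi_<\nabla u.$$

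Then $\phi b=b$ and $\nabla u=\phi_>\nabla u^b+\phi_<\xi$.

Let $Q$ be the quadratic part of $\sum wf^\ell$, and set $Y(\zeta)=Q(\zeta)-Q(\phi_>\zeta)-Q(\phi_<\zeta)$. Then $\sum w(f^\ell-P\alpha)$ equals

$$\mathcal H=\mathcal H_0+Q(\xi)+W,\qquad\mathcal H_0=\sum w|b|^2,$$

$$W=Q(\nabla u^b)-\sum w|\phi b|^2+Y(\nabla u)+\sum w\,(f^\ell_{\ge3}-P\alpha).\tag{11}$$

In $W$ we express $\nabla u$ through $u^b$ and $\xi$. Every factor $b$ or $\bar b$ in $W$ then carries the filter $\phi$.

We now treat $b,\bar b,\xi$ as independent symbols with an auxiliary product $\star_0$. On $b,\bar b$ it is the product that $\star$ would induce if $\eta=\Phi_*^{1/2}u$, while $\xi$ has no contractions. Thus $[b_x,\bar b_y]=h\,\omega(x-y)$, and $\xi$ is a classical field.

The contractions of $\star$ and $\star_0$ differ by multipliers of size $h\ell^{-2}$ supported on $|k|\le2/\ell$. Their kernels therefore differ by at most

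$$Ch\ell^{-4}.\tag{12}$$

### Normal form

Let each $\zeta_y$ stand for a component of $b,\bar b$ or $\xi$. We say that $\sum F_m(y_1,\dots,y_m)\zeta_{y_1}\cdots\zeta_{y_m}$ has *size* $S$ if, for all $m\ge1$, $j$, $y_j$ and $s$,

$$\frac{\delta^{m-2}}{w(y_j)}\sum_{y_i:\,i\ne j}|F_m|\Big(1+\frac{{\rm diam}\,y}\ell\Big)^s\lesssim S.\tag{13}$$

A multiplier whose $j$th derivatives are $O((|k|+1/\ell)^{-j})$ has a kernel of norm $O(\ln\ell)$ in $\ell^1$ with weight $(1+|x|/\ell)^s$. This follows by dyadic decomposition in $k$. In the same norm,

$$\|e^{-\tau\omega}\|\lesssim1,\qquad\int_0^\infty\|\omega e^{-\tau\omega}\|\,d\tau\lesssim\int_0^\infty\frac{e^{-c\tau/\ell^2}}{1+\tau}\,d\tau\lesssim1.\tag{14}$$

The perturbation $W$ has size $h^\kappa$. Its cubic and higher terms have size $\delta$, and the pressure term has size $h/\delta$. The other quadratic terms reduce to $\tilde O(1/\ell)$ for constant $w$, and $w$ varies relatively by $\ell/R=h^\kappa$ over distance $\ell$. Normal ordering preserves these bounds, since each self-contraction gives a factor $h/\delta^2$.

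Let $W_+$ collect the normal-ordered terms containing $\bar b$ but no $b$. Divide their kernels by $w$ at the first $\bar b$, and call the result $W_+'$. Set

$$A=\frac1h\int_0^\infty W_+'(e^{-\tau\omega}\bar b,\xi)\,d\tau-{\rm h.c.}\tag{15}$$

Every term of a commutator $[A,F]$ has a contraction joining $A$ to $F$. That contraction supplies $h\omega e^{-\tau\omega}$, and any further one supplies $h/\delta^2$. By (14), if $W_+$ has size $S$, then ${\rm ad}_A$ multiplies sizes by $S$.

For constant $w$, the $\tau$ integral gives $[A,\mathcal H_0]=-W_+-\bar W_+$ exactly. For our $w$, the difference has size $h^\kappa S$. Applying $e^{{\rm ad}_A}$ therefore reduces the size of $W_+$ from $S$ to $h^\kappa S$, and the rest of $W$ keeps size $h^\kappa$.

After finitely many steps $W_+$ is negligible. The composition $T$ of the truncated exponentials preserves products and conjugation, and is invertible, up to negligible errors. We obtain

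$$T\mathcal H=Q(\xi)+E(\xi)+\sum_{x,y}\sqrt{w_xw_y}\;\bar b_x\star_0(\delta_{xy}+\mathsf M_{xy})\star_0b_y,\tag{16}$$

where $\mathsf M$ is a Hermitian matrix of polynomials whose term has size $h^\kappa$. Expand $(1+\mathsf M)^{1/2}$ in its binomial series and put

$$B=T^{-1}\big[(1+\mathsf M)^{1/2}\star_0\sqrt w\,b\big].$$

Then $\mathcal H=Q(\xi)+E(\xi)+\sum\bar B_x\star_0B_x$, up to a negligible error.

The degree-$m$ kernel of $B_x/\sqrt{w_x}$ is $\tilde O(\delta^{1-m})$ when summed over all but one of the points $x,y_1,\dots,y_m$, with the decay in (13). By (12), replacing $\star_0$ by $\star$ thus costs $\tilde O(h\ell^{-4})$.

### The classical term

Write $E=E^{(0)}+E^{(1)}+E^{(\ge2)}$ according to the degree in $\xi$. By (13) and Cauchy–Schwarz,

$$|E^{(\ge2)}|\lesssim h^\kappa\sum w|\xi|^2.\tag{17}$$

The other two terms are finite sums of connected diagrams, with vertices from $\mathcal H_0$ and $W$ and with contractions as lines. Each vertex carries $w$ and each generator (15) carries $1/w$, so a diagram has degree one in $w$. We pair the denominator $\sum\omega$ of each generator with the factor $\omega$ of one line that contracts it. This gives a ratio between 0 and 1.

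A diagram with $m$ loops carries $h^m$, and a tree with at most one $\xi$ contains $P$. Each diagram is thus a product of factors $w^{\pm1}$, summed against a translation-invariant kernel that is $\tilde O(h)$ and decays rapidly beyond $\ell$.

Expand these factors about one vertex in $E^{(0)}$, and about the position of $\xi$ in $E^{(1)}$. The remainder of order $j$ carries $(\ell/R)^j$ and is eventually negligible. The coefficients are derivatives at $p=0$ with respect to the momenta $p$ entering at the weights. Three facts control them.

(i) A diagram that is disconnected by cutting one line vanishes near $p=0$. That line has momentum $O(p)$. Following it through the two-leg vertices $\mathcal H_0$, we reach a vertex of $W$, whose filter $\phi$ is zero.

(ii) In any other diagram, each line momentum at $p=0$ is uniformly distributed over the zone under the loop integration. Let $q$ be $1/\ell$ plus the smallest modulus of a line momentum. Then $\int q^{-1}=O(1)$ and $\int q^{-2}=O(\ln\ell)$. The region $q\le C/\ell$ has measure $O(\ell^{-2})$.

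(iii) Each derivative of a line, a ratio, a filter or a short-range vertex costs at most $C/q$. A long-range vertex has weight $ds/s^2$ and contains at least one factor $(u_v-u_0)/s$, with rapid decay for $|v|\gg s$. On a $b$ leg this factor is at most $C\min(1,1/s|k|)$, and its $j$th derivative is at most $C|k|^{-1}(s+1/|k|)^{j-1}$. On a $\xi$ leg each derivative costs $Cs$.

After integration over $s\le\ell$, the $j$th derivative of an integrand in $E^{(0)}$ is $\tilde O(h\ell^{j-2}q^{-2})$ for $j\ge2$. In $E^{(1)}$ it is $\tilde O(h\ell^{j-1}q^{-1})$ for $j\ge1$. The first-order terms of $E^{(0)}$ are multiples of $\sum\nabla w=0$. Hence

$$E^{(0)}=e_\ell+\tilde O(hR^{-2}),\qquad E^{(1)}=\sum_xw\big[(P_\ell-P)\,{\rm tr}\,\xi_x+\tilde O(h/R)|\xi_x|\big],\tag{18}$$

up to negligible terms, where $e_\ell$ and $P_\ell$ are computed at constant $w$. Lattice rotations, and reflection combined with complex conjugation, leave the trace as the only invariant linear function of a constant $\xi$. Neither $e_\ell$ nor $P_\ell$ depends on $P$, because periodic displacements do not change $\sum\alpha_x$.

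Both $e_\ell$ and $P_\ell$ are polynomials in $h$. Changing $\ell$ to $\ell'\in[\ell,2\ell]$ alters their integrands in two ways. It changes them on the region $q\le C/\ell$. It also adds long-range vertices, bounded by $C\ell^{-2}q^{-1}$ in $e_\ell$ and by $C/\ell$ in $P_\ell$. By (ii), the coefficients change by $O(\ell^{-2}\ln^C\ell)$ and $O(\ell^{-1}\ln^C\ell)$, respectively. They therefore converge as $\ell\to\infty$. We define $e_*$ and $P$ as the limits, so that

$$|e_\ell-e_*|\lesssim h\ell^{-2},\qquad|P_\ell-P|\lesssim h/\ell.\tag{19}$$

The order-$h$ term of $e_*$ comes from normal ordering $|b|^2$. It is $\frac h8\langle{\rm tr}\,\Phi+2\sqrt{\det\Phi}\rangle_{\rm BZ}=e_1h$.

Finally, $Q(\xi)$ dominates the weighted squared strain of $\phi_<u$. Let $S_k$ be the squared strain summed over the disc of radius $2^kR$. Korn's inequality on successive discs gives one infinitesimal rotation $\xi_0$ with

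$$\sum_{|x|\le2^mR}|\xi-\xi_0|^2\le C\sum_{k\le m}8^{m-k}S_k.$$

The filter $\phi_<$ changes $\vartheta(v/R)\bar v$ negligibly, so (9) gives $|\xi_0|^2\le C(S_0+h)/R^2$. Summing against $w$ yields

$$\sum w|\xi|^2\le CQ(\xi)+ChR^{-2}+\tilde O(h^{M'}).\tag{20}$$

Thus $Q(\xi)$ absorbs (17). By Cauchy–Schwarz it also absorbs $E^{(1)}$, at a cost $\tilde O(h\ell^{-2})$. This proves (10).

## IV. CORRELATION ENERGY OF THE WIGNER CRYSTAL

### Lower bound

For every LLL state, every polynomial $B$ and every smooth localized $G\ge0$,

$$\left\langle\sum_{\beta,\gamma}\frac{(-h)^{|\beta|+|\gamma|}}{\beta!\,\gamma!}\,(\partial^\gamma\bar\partial^\beta G)\;\overline{\bar\partial^\beta B}\star\bar\partial^\gamma B\right\rangle=\int G\,|\hat B\Psi|^2\ge0,\tag{21}$$

where $\hat B$ is $B$ projected to the LLL. To check this, use the generating function $B=e^{s\cdot z+t\cdot\bar z}$, for which $\hat BF(z)=e^{s\cdot(z+ht)}F(z+ht)$, and shift the integration variables. For polynomials this is just integration by parts, so it also holds on the torus. Only the particles on which $B$ depends are differentiated.

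Take scales $\ell_j=2^jh^{-\kappa}$ for $0\le j\le J$, and put $L=\ell_J$. Let $G_j(i)$ be the product of $\chi$ over all particles within $11\rho_j$ bonds of $i$, and set $G_{J+1}=0$. Define

$$(\mathsf A_jF)(i)=\sum_{v\in H_{\rho_j}}w_j(v)F(\sigma_iv),$$

with value zero if there is no chart. On the functions used here, these operators are ordinary symmetric convolutions inside a larger chart. Set

$$p_j=\mathsf A_0\cdots\mathsf A_{j-1}(G_j-\mathsf A_{j+1}G_{j+1}).$$

Each $p_j$ is nonnegative, because $G_{j+1}(\sigma_iv)$ contains all the factors of $G_j(i)$. It is supported on centers of perfect crystals of radius $9\rho_j$. The sum telescopes:

$$\sum_j\mathsf A_jp_j=\mathsf A_0G_0=:\pi,\qquad0\le\pi_i\le\chi_i,\qquad\sum_i(1-\pi_i)\le C\rho_0^2\mathcal D.\tag{22}$$

The last bound uses the fact that regular particles are separated from all others.

Put $\tilde f_i=f_i-P\alpha_i-e_*$. By (8) and (22),

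$$U-N(e_0+e_*)=\sum_i(1-\pi_i)\tilde f_i+\sum_{j,i}p_j(i)\sum_{v\in H_{\rho_j}}w_j(v)\tilde f_{\sigma_iv}.\tag{23}$$

Since $\tilde f_i\ge f_i/2-Ch$, the first sum is at least $(c\delta^2-Ch^{1-6\kappa})\mathcal D$.

In the second sum we replace $f$ by $f^{\ell_j}$. The terms $s>\ell_j$ are positive. To control particles outside the chart, let $Z_i$ be the sum over unit squares of their squared occupation times $(1+\text{distance to }x_i)^{-3}$. If $Z_i\le h^{-M'}$, rapid decay makes their influence negligible. Otherwise $f\ge0\ge f^{\ell_j}-h^{M'}Z_i$. The sum of $Z_i$ over regular particles is at most $C(N+U)$, so the total error is $\tilde O(h^{M'})(N+U)$.

Average over the six charts at $i$, and over $\theta$ with a smooth probability density supported in (9). Apply (10). Then apply (21), with $G$ equal to $p_j(i)$ times the angular density, restricted to one assignment of particle indices to the chart. This $G$ is smooth in the positions on $H_{8\rho_j}$: a factor $\Theta$ vanishes before any of these particles can gain or lose a bond.

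The term $\beta=\gamma=0$ of (21) is the sum of squares in (10). To bound the other terms, put

$$D_j(i)=\mathbf 1_{j=J}+\sum_{|x_{i'}-x_i|\le C\rho_j}(1-\chi_{i'}).$$

Then $p_j(i)\le D_j(i)$. Derivatives of $G$ are of two kinds.

* A derivative of a factor $\chi_{i'}$ costs $1/\delta$. By our choice of $\Theta$, the differentiated factor also carries $\tilde O(1-\chi_{i'})$, up to a negligible term.
* A derivative of the angular density costs $h^{-1/2}R^{-2}$, and only $O(R^2)$ particles enter that density.

Consider a term with $m\ge1$ derivatives. Fix one differentiated site $v$, and sum over $x$ and the other sites. The kernel bound on $B$ gives $\tilde O(w(v)\delta^{2-m})$. Since $w\le CR^{-2}$, the whole term is

$$\tilde O\big(\delta^2(h^{1/2}/\delta)^mR_j^{-2}D_j(i)\big).$$

Together with the error in (10), each pair $(j,i)$ therefore costs $\tilde O(h^{5/6}\ell_j^{-2}D_j(i))$, plus a negligible amount.

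A defect enters $D_j(i)$ for at most $C\rho_j^2$ regular particles $i$, and there are $O(|\ln h|)$ scales. The total cost is

$$\tilde O\big(h^{5/6-4\kappa}\mathcal D+NL^{-2}\big).$$

The first part is much smaller than the gain $c\delta^2\mathcal D=ch^{2/3}\mathcal D$. For every state with $\langle U\rangle\le CN$, we conclude that

$$\langle U\rangle\ge N(e_0+e_*)+c\delta^2\langle\mathcal D\rangle-N\,\tilde O(L^{-2}+h^{M'}).\tag{24}$$

### Upper bound

Take $\ell=h^{-M'}$, constant $w$ and $\xi=0$. Carry out the normal form on $\Lambda/n_1\Lambda$ with $n_1=\lceil\ell^2\rceil$, so that momentum sums differ negligibly from integrals. Let $u_v$ be the coordinates of $n_1^2$ distinguishable particles in the planar LLL, and put $\eta=\Phi_*^{1/2}u$. The $b$ are now actual operators, with a Gaussian vacuum $\Omega$.

The polynomial $\sum f^\ell_x$ differs from $\mathcal H$ only in terms with a leg of momentum below $2/\ell$. By (i), (ii) and (19), the vacuum expectation of $T\sum f^\ell_x$ is $e_*$ per site, up to a negligible error.

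To realize $T$ by a unitary operator, stop the integral (15) at $\tau=\ell^2/h$. Write its Weyl symbol as a polynomial in the components $y$ of $e^{-\tau\omega}\eta$. Replace each $y$ by $\delta\,\mathsf s(y/\delta)$, where $\mathsf s(t)=t+O(t^{K})$ is a real trigonometric polynomial and $K$ is large. This gives a bounded anti-Hermitian operator $\tilde A$.

For real linear forms $\lambda,\lambda'$ in $\eta$, we have $\|[e^{i\lambda},e^{i\lambda'}]\|\le|[\lambda,\lambda']|$. Consider superpositions of exponentials $e^{i\lambda}$ with $\|\lambda\|_1\lesssim1/\delta$. By (14), ${\rm ad}_{\tilde A}$ preserves this class and multiplies the total absolute coefficient by $\tilde O(h^\kappa)$. The series for $e^{{\rm ad}_{\tilde A}}$ can thus be truncated in operator norm with any prescribed power accuracy. In the remaining finite vacuum expectations, $y/\delta$ is of order $h^{1/6}$, so $\mathsf s(t)$ may be replaced by $t$.

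Hence $\Psi_1=e^{-\tilde A_1}e^{-\tilde A_2}\cdots\Omega$ reproduces the formal expectations of such observables. In particular, take

$$\int_0^1\sin^{2m}(ty/\delta)\,dt\ \ge\ c\min(1,|y/\delta|^{2m}),$$

with $y$ a component of $\eta_x$. Its expectation is $\tilde O((h/\delta^2)^m)$, because ${\rm ad}_A$ never lowers the degree when $h$ is given degree two. So all $|\eta_x|\le\delta h^{1/12}$, except with probability below any prescribed power of $h$.

Multiply $\Psi_1$ by a smooth cutoff equal to one on this event and supported where all $|\eta_x|\le2\delta h^{1/12}$. On its support $|\nabla u|\lesssim\delta h^{1/12}$ and $|u|\le\ell$. There $f^\ell$ agrees with its trigonometric replacement up to a negligible error, and $f-f^\ell\le C/\ell$.

Translate particle $v$ magnetically to $(1-C\ell/n_1)v$. Fill the torus with copies of this patch, separated by corridors of width $4\ell$. For $N\ge h^{-C}$ and a large enough constant in the compression, there are between $N(1+\ell/n_1)$ and $N(1+C'\ell/n_1)$ particles. A finite patch determines its own labels, so different permutations have disjoint supports. Antisymmetrization therefore does not change the energy. By positivity of the potential, each patch has at most its periodic energy. Compression and the interaction between patches add $\tilde O(1/\ell)$ per particle.

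The mean number of particles outside the LLL is at most the excess kinetic energy in cyclotron units. This energy comes only from derivatives of the cutoff. It is at most $\epsilon N$, with $\epsilon$ any prescribed power of $h$. Trace out the higher Landau levels.

In any fermionic LLL state, the pair density at distance $r$ is at most $Ch^{-2}\min(1,r^2/h)$. Distances $r<t$ and $r>1/t$ thus contribute at most $CNh^{-3}t$, and we take $t=h^3/\ell$. At the other distances the potential is at most $t^{-3}$. The mean number of partners is at most $C/(ht^2)$, by the support condition before projection and by the Pauli principle after it. By Cauchy–Schwarz, projection changes this part of the energy by at most $N\sqrt\epsilon$ times a fixed power of $1/h$.

With probability at least $1-C\epsilon\ell$, at least $N$ particles remain. On a fixed torus the ground-state energy increases with the particle number. Therefore

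$$E_N\le N\big(e_0+e_*+\tilde O(h^{M'})\big).\tag{25}$$

Taking $L$ comparable to $h^{-M'/2}$ in (24), we find for every ground state

$$\frac{E_N}N=e_0+e_*+\tilde O(h^{M'}),\qquad\frac{\langle\mathcal D\rangle}N\lesssim h^{M'-2/3}.\tag{26}$$

Since $e_*$ is a polynomial in $h$ and $M'$ is arbitrary, this proves (3). Uniqueness of asymptotic series makes the coefficients independent of $M'$. At most $Cn^2\mathcal D$ particles fail to be centers of perfect crystals of radius $n$, so the statement on defects also follows.

## V. QUANTUM FLUCTUATIONS OF THE WIGNER CRYSTAL

Let $n\le\nu^{-M}$, take $M'\ge40(M+1)$, and now choose $L$ comparable to $h^{-M'/4}$. On a hexagon of radius $n$ inside a chart, define the quadratic forms

$$O_+=\min_{c_0\in\mathbb C}\frac1{|H_n|}\sum_v|u_v-c_0|^2,\qquad O_-=\min_{c_0,c_1\in\mathbb C}\frac1{|H_n|}\sum_v|u_v-c_0-c_1v|^2.$$

The first fits only a translation, and the second fits a similarity. Hence $O_-\le u_n^2\le O_+$.

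For either form $O$, the polynomial $\sum_xw(x)O_x$ at the top scale has size $n^2$. Apply $T$, normal order, and invert the square root in (16). This gives

$$\sum_xw(x)O_x=c_O+E_O(\xi)+\sum_x(\bar B_x\star_0Y_x+\bar Y_x\star_0B_x).$$

Here $c_O$ is a constant, $E_O$ has size $n^2$ and no constant term, and $Y/n^2$ obeys the same bounds as $B$.

Add $\pm L^{-1}$ times this identity to $\mathcal H$ and complete the square with $B\pm Y/L$. The term $c\sum w|\xi|^2$ absorbs $E_O/L$. Then (10) holds with $f^\ell$ replaced by $f^\ell\pm(O-c_O)/L$, with error $\tilde O(n^4L^{-2})$.

Repeat the lower bound with this change at $j=J$, and compare with (25). The top-scale weight $\mathsf A_Jp_J$ differs from one by a total of at most $C\rho_J^2\mathcal D$, which (26) controls. We obtain

$$c_{O_-}-O(h^2)\le a^2\Gamma_n^2\le c_{O_+}+O(h^2).\tag{27}$$

The constant $c_O$ is a sum of diagrams with one vertex $O$. By (i)–(iii), terms with derivatives of $w$ contribute $\tilde O(n^3/L)$. As a form in $u$, the vertex $O$ has a bounded Fourier kernel. In terms of $b$ it is therefore at most $C/(|k_1||k_2|)\le Cq^{-2}$. By (ii), diagrams with two or more loops contribute $\tilde O(h^2)$, uniformly in $n$.

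Up to $\tilde O(h/L)$, the one-loop term is the expectation of $O$ with the vacuum covariance

$$\mathsf C(k)=\frac h4\Big(1+\sqrt{\det\Phi}\;\Phi^{-1}\Big).\tag{28}$$

This matrix is bounded by $Ch$, so removing the fitted modes changes the expectation by $O(h/n^2)$. Thus

$$c_{O_\pm}=\frac h4\left\langle\frac{(\sqrt{\lambda_1}+\sqrt{\lambda_2})^2}{\sqrt{\lambda_1\lambda_2}}\right\rangle_{\rm BZ}+O(h/n^2)+\tilde O(h^2).$$

Since $h/4a^2=\sqrt3\,\nu/8\pi$, this proves (4). Equation (37) of Ref. [5] has the form of the leading term, with the zone average replaced by its Debye approximation.

Three consequences follow. First, for a reciprocal vector $\mathbf G$ of the best-fitting lattice,

$$\Big|\frac1{|H_n|}\sum_{v\in H_n}e^{i\mathbf G\cdot\sigma_i(v)}\Big|\ge1-\tfrac12|\mathbf G|^2u_n(i)^2.$$

The mean Bragg amplitude is therefore $1-O(\nu)$ on patches of every radius up to $\nu^{-M}$.

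Second, at fixed $l_0$ the energy per area is proportional to $\nu^{5/2}E_N/N$. Suppose a filling $\nu$ minimizes the grand-canonical energy density on an interval of chemical potentials. Compare it with the fillings $\nu\pm\nu^M$, using (3) to order $2M$. The interval then has length $O(\nu^M)$, for every $M$.

Third, particle–hole conjugation maps the LLL Hamiltonian at filling $\nu$ to that at $1-\nu$, plus a constant. All the results therefore hold for the holes as $\nu\to1$.

## VI. CONCLUSIONS

We have shown that the exact ground states of dipolar fermions in the LLL do not melt at any order in the filling factor. They are defect-free triangular crystals on all scales $\nu^{-M}$, with the mean square displacement (4), and their energy has the complete expansion (3). The comparison is with all LLL states. This replaces the local stability of an assumed crystal [3,5] by a statement about the true ground state. The proof relies on the computer-assisted classical theorem of Ref. [8].

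The thresholds $\nu_M$ are not explicit, so the result does not decide between the estimates $1/7$ and $1/15$ for the transition. It also does not prove order at infinite distance for a fixed $\nu$. It shows that any liquid surviving at small $\nu$ must look like a perfect crystal on every power-law scale, and must have a plateau narrower than every power of $\nu$. Finite thickness and Landau-level mixing have not been treated.
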